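\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{situation}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\renewcommand{\phi}{\varphi}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\puiseux}{\mathbb{R}\{\!\{t\}\!\}}

\title[Connected real complete intersections]{Stable birational types of connected real complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a very general real complete intersection of dimension $n\geq 3$ and degree divisible by $4$, other than an even-dimensional intersection of two quadrics. Suppose that $X(\R)$ is nonempty and that its loops are contractible in real projective space. We show that every smooth projective real variety stably birational to $X$ has dimension at least $n$, carries the primitive Hodge structure of $X$, and has real Betti numbers at least those of $X$ in degrees below $n$. The same holds for double covers of projective space with branch degree divisible by $4$. Over the field of real Puiseux series, we determine all dimensions $n\geq 3$ and multidegrees, cubic hypersurfaces aside, for which semi-algebraic connectedness implies stable rationality: only quadrics, and intersections of two quadrics whose dimension is a power of $2$, have this property.
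\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth, projective, geometrically connected variety over a real closed field $R$. The number of semi-algebraic components of $X(R)$ depends only on the stable birational class of $X$, so it equals $1$ when $X$ is stably rational. For geometrically rational surfaces the converse is a theorem of Comessatti. Colliot-Th\'el\`ene, Pirutka and Scavia \cite{CPS} have shown that, over the field $\puiseux$ of real Puiseux series, the converse fails for smooth intersections of two quadrics in $\P^5$ and $\P^9$, for smooth cubic threefolds, and for some quadric and conic bundles. They ask what happens over $\R$, and in other dimensions.

We prove that over $\R$, for a large class of varieties, the stable birational class retains far more than the number of components. Consider a smooth real variety $X$ of dimension $n\geq 3$ which is either a complete intersection of degree divisible by $4$, or a double cover of $\P^n$ with branch degree divisible by $4$. We exclude even-dimensional intersections of two quadrics. Suppose that $X(\R)$ is nonempty and that its loops become contractible in real projective space. This holds for instance if $X(\R)$ is a sphere, or if it misses a hyperplane. If $X$ is very general, then it is not $CH_0$-trivial, and every smooth projective real variety $X'$ stably birational to $X$ satisfies the following (Theorem \ref{main} and Proposition \ref{general}):
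\begin{enumerate}
\item[(i)] $\dim X'\geq n$;
\item[(ii)] the Hodge structure $H^n(X(\C),\Q)_{\rm prim}$ embeds in $H^n(X'(\C),\Q)$;
\item[(iii)] $b_i(X'(\R))\geq b_i(X(\R))$ for $i<n$, with coefficients in $\Z/2$.
\end{enumerate}
In each of these families, the members whose real locus is a sphere thus fall into uncountably many stable birational classes. Some are defined over $\Q$ and are stably rational over no real closed field (Theorem \ref{spheres}). For hypersurfaces of odd dimension, the stable birational class determines $X$ up to isomorphism (Theorem \ref{torelli}).

Over $\puiseux$, and over any non-archimedean real closed field, we settle the existence problem for all complete intersections except cubic hypersurfaces. Smooth examples of dimension $n\geq 3$ which are semi-algebraically connected and not $CH_0$-trivial exist:
\begin{enumerate}
\item[(iv)] in every multidegree other than $(2)$, $(3)$ and $(2,2)$ (Theorem \ref{alltypes});
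\item[(v)] in multidegree $(2,2)$ if and only if $n$ is not a power of $2$ (Theorem \ref{twoquadrics}).
\end{enumerate}
Statement (v) answers the question in \cite[Remarque 5.7]{CPS}.

Here is how this relates to earlier work.
\begin{enumerate}
\item A smooth intersection of two quadrics in $\P^5$ with no line is not rational, by Hassett--Tschinkel \cite{HT} and Benoist--Wittenberg \cite{BW23}. Tschinkel and Zhang \cite[Example 5.2]{TZ} have found one with no real line which is stably rational. So a generality hypothesis is needed in (i)--(iii). In $\P^6_\R$, connectedness implies rationality, by Hassett, Koll\'ar and Tschinkel \cite{HKT}.
\item The examples of \cite{CPS}, like those of Benoist and Pirutka \cite{BP}, come from an infinitesimal degeneration and from unramified classes introduced in \cite{CP}. That method does not apply over $\R$.
\item Over $\C$, very general cubic threefolds \cite{EGFS} and very general hypersurfaces of degree at least $4$ \cite{Ho,BBPZ} are now known not to be stably rational. For these, the mere existence of connected stably irrational real examples follows. No such argument is available for intersections of $r$ quadrics, which are rational over $\C$ once $n$ is large with respect to $r$.
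\item Voisin \cite[Theorem 1.4]{Vo17} showed that a decomposition of the diagonal expresses the intersection form of $X$ through varieties of dimension $n-2$. We borrow her argument in Theorem \ref{even}. She also used the absence of endomorphisms of the Hodge structure to prove a dichotomy for complex cubics \cite[Theorem 1.3]{Vo17} which is close in spirit to (i).
\end{enumerate}

Our starting point is a vanishing theorem in equivariant cohomology (\S\ref{s1}). Benoist \cite{Be} proved a vanishing of this kind for double covers with no real points, and our proof uses the Wu relations, as Benoist and Wittenberg do in \cite{BW24}. The vanishing ties the hyperplane class to the primitive cohomology. It forces one of Voisin's auxiliary varieties to have no real point, and a count modulo $4$ then gives a contradiction (\S\ref{s2}). The consequences over $\R$ are drawn in \S\ref{s3}. In \S\ref{s4} we obtain (iv) by combining the vanishing with specialization, and (v) by extending the construction of \cite[\S 5]{CPS}.

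One would like a complete list over $\R$ as well, and we do not obtain it. Our argument over $\R$ does not reach complete intersections whose degree is not divisible by $4$. We prove nothing about cubic hypersurfaces.

\subsection*{Notation and background}
Connected spaces are nonempty. ``Very general'' means outside a countable union of proper Zariski closed subsets of the space of equations. A smooth projective geometrically connected $k$-variety $X$ is \emph{$CH_0$-trivial} if $\deg\colon CH_0(X_F)\to\Z$ is bijective for every field $F\supset k$. Equivalently, the diagonal $\Delta$ is rationally equivalent to $X\times z+\phi$, where $z$ is a zero-cycle of degree $1$ and $\phi$ is supported on $D\times X$ for a closed subset $D\neq X$. Stably rational and retract rational varieties are $CH_0$-trivial.

Let $G=\operatorname{Gal}(\C/\R)=\{1,\sigma\}$. For a real variety $V$, put
\[H^k(V)=H^k(V(\C),\Z/2),\qquad H^k_G(V)=H^k_G(V(\C),\Z/2).\]
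Let $\omega\in H^1_G(V)$ be the class of $-1$. There is an exact sequence
\begin{equation}\label{les}
H^{k-1}_G(V)\xrightarrow{\omega}H^k_G(V)\xrightarrow{\res}H^k(V)\xrightarrow{\tr}H^k_G(V)\xrightarrow{\omega}H^{k+1}_G(V),
\end{equation}
with $\res\circ\tr=1+\sigma$. If $V(\R)\neq\emptyset$, then $\omega$ is not nilpotent. If $V(\R)=\emptyset$, then $H^*_G(V)=H^*(V(\C)/G,\Z/2)$ is finite.

A real correspondence $\Gamma\in CH_*(V\times V')$ between smooth projective varieties induces a map $\Gamma^*$ from the cohomology of $V'$ to that of $V$, and a map $\Gamma_*$ in the other direction. This applies to integral cohomology, to $H^*$ and to $H^*_G$, and these maps commute with the arrows of \eqref{les}. We refer to \cite[\S 1]{BW20} for these facts.

\section{A vanishing criterion in equivariant cohomology}\label{s1}

\begin{situation}\label{sit}
Let $X$ be a smooth projective real variety of dimension $n\geq 2$, with a morphism $X\to\P^N_\R$ of one of two kinds:
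\begin{enumerate}
\item[(A)] the inclusion of a complete intersection whose degree $d$ is divisible by $4$;
\item[(B)] a double cover $y^2=f(x_0,\dots,x_n)$ with $\deg f$ divisible by $4$; here $N=n$ and we put $d=2$.
\end{enumerate}
We assume:
\begin{enumerate}
\item[(L)] every loop of $X(\R)$ becomes contractible in $\P^N(\R)$.
\end{enumerate}
We write $h$ for the hyperplane class in each of our cohomology theories.
\end{situation}

The map $X(\C)\to\P^N(\C)$ is $n$-connected, by the Lefschetz theorem in case (A) and by \cite[\S 9]{FL} in case (B). Hence $H^*(X(\C),\Z)$ is torsion free, it has the Betti numbers of $\P^n$ outside degree $n$, and $h^{n/2}$ is indivisible if $n$ is even. It also follows that
\begin{equation}\label{lef}
(\Z/2)[\omega,h]\to H^*_G(X)\text{ is bijective in degrees $<n$ and injective in degree $n$.}
\end{equation}
As an equivariant real plane bundle, $\mathcal O(k)$ has total Stiefel--Whitney class $1+\omega+kh$. The Euler sequence and the normal bundle sequence give
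\begin{equation}\label{sw}
w(T_X)=(1+\omega+h)^a(1+\omega)^{n-a}
\end{equation}
for some integer $a$. In case (B), $X$ is a divisor of class $\mathcal O(2e)$ in the total space of $\mathcal O(e)$, with $e$ even, so we may take $a=n+1$. Finally,
\begin{equation}\label{chi}
\chi(X(\C))\equiv (n+1)d \pmod 4.
\end{equation}
Indeed, in case (A) the class $c_n(X)$ is an integral multiple of $h^n$. In case (B) the Euler characteristic is $2(n+1)$ minus that of the branch divisor, which is divisible by $4$ for the same reason.

\begin{thm}\label{vanish}
In Situation \ref{sit}, put $\epsilon=0$ if $X(\R)=\emptyset$ and $\epsilon=1$ otherwise. Then $\omega^ih^j=0$ in $H^*_G(X)$ whenever $i\geq 1$, $j\geq\epsilon$ and $i+2j>n$.
\end{thm}

\begin{proof}
If $\epsilon=0$, let $Y=X(\C)$. Suppose $\epsilon=1$. By (L), the real line bundle defined by $\mathcal O(1)$ on $X(\R)$ is trivial. So $\mathcal O(1)$ has an equivariant $C^\infty$ section on $X(\C)$ with no zero on $X(\R)$. As $G$ acts freely off $X(\R)$, we may take this section transverse to the zero section, and we let $Y$ be its zero locus.

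Put $p=n-\epsilon$. In both cases $W=Y/G$ is a closed manifold of dimension $2p$, and
\[w(T_W)=(1+\omega+h)^{a-\epsilon}(1+\omega)^{n-a}.\]
For $0\leq k\leq p$, let $\lambda_k=\int_W\omega^{2k}h^{p-k}\in\Z/2$.

A generic equivariant section of $\mathcal O(1)^{\oplus p}$ on $Y$ has $d$ zeros, counted with signs. Conjugate zeros have the same sign, since $\sigma$ multiplies the orientations of both $Y$ and the bundle by $(-1)^p$. Hence $\lambda_0\equiv d/2\pmod 2$.

We claim that $\lambda_k=0$ for $k\geq1$. Wu's theorem says that
\[\int_W\Sq(z)\,w(T_W)^{-1}=\int_Wz\]
for every class $z$. Take $z=\omega^{k-1}h^{p-k}$, which has degree $<2p$. Since $\Sq(\omega)=\omega(1+\omega)$ and $\Sq(h)=h(1+\omega+h)$, we find
\[\int_W\frac{\omega^{k-1}h^{p-k}}{1+\omega}\Bigl(1+\frac{h}{1+\omega}\Bigr)^{n-k-a}=0.\]
For $k=1$ this reads $\lambda_1=(n-1-a)\lambda_0$. The second factor vanishes in case (A) and the first in case (B). For $k\geq2$ every term is divisible by $\omega$, so the relation expresses $\lambda_k$ linearly in terms of $\lambda_1,\dots,\lambda_{k-1}$. The claim follows.

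Let $\xi=\omega^ih^{j-\epsilon}$. For $M$ large, consider the closed manifold $X_M=(X(\C)\times S^M)/G$, with the antipodal action on the sphere. It is enough to show that $h^\epsilon\xi$ vanishes on $X_M$. Let $\gamma$ be a class of complementary degree on $X_M$. Integration along $S^M$ turns it into a class $\gamma'\in H_G^{2n-i-2j}(X)$. The submanifold $Y_M=(Y\times S^M)/G$ is Poincar\'e dual to $h^\epsilon$ and is a sphere bundle over $W$. Therefore
\[\int_{X_M}h^\epsilon\xi\gamma=\int_{Y_M}\xi\gamma=\int_W\xi\gamma'.\]
The degree of $\gamma'$ is less than $n$, so $\gamma'$ is a polynomial in $\omega$ and $h$ by \eqref{lef}. As $i\geq1$, the last integral is a sum of numbers $\lambda_k$ with $k\geq1$, hence zero. We conclude by Poincar\'e duality on $X_M$.
\end{proof}

\section{The decomposition of the diagonal revisited}\label{s2}

Throughout this section, $X$ is as in Situation \ref{sit}, with $n\geq3$ and $X(\R)\neq\emptyset$. Let $P$ be the primitive lattice. It is $H^n(X(\C),\Z)$ if $n$ is odd, and the orthogonal complement of $\eta=h^{n/2}$ if $n$ is even. It is nonzero, and the intersection form $\langle\ ,\ \rangle$ is nondegenerate on it. Let $\overline P$ be its image in $H^n(X)$. For $n$ even, $\overline P$ is the hyperplane orthogonal to $\eta$, and it contains $\eta$ because $d$ is even. We assume:
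\begin{enumerate}
\item[(S)] for every real correspondence $\phi\in CH_n(X\times X)$, the map $\phi^*$ acts on $P$ as multiplication by an integer $m(\phi)$.
\end{enumerate}
The transpose $\phi^t$ acts by the adjoint map, so $m(\phi^t)=m(\phi)$.

\begin{prop}\label{link}
If $m(\phi)$ is odd, then $\phi^*$ is bijective on $H^k(X)$ for $0<k<2n$.
\end{prop}

\begin{proof}
We first check that $(\phi^*)^2$ is the identity on $H^n(X)$. This is clear for $n$ odd. For $n$ even, the endomorphism $\psi=\phi^*-m(\phi)$ of $H^n(X(\C),\Z)$ and its adjoint both kill $P$. So the image of $\psi$ lies in $\Z\eta$. As $\eta\in\overline P$, we get $\psi^2=0$ modulo $2$, as required.

Now let $0<2j<n$. By Theorem \ref{vanish}, the class $\omega^{n-2j}h^j$ is killed by $\omega$. By \eqref{les} it lies in $\tr(H^n(X))$, so it is fixed by $(\phi^*)^2$. Multiplication by $\omega^{n-2j}$ is injective on $H^{2j}_G(X)$ by \eqref{lef}. Hence $h^j$ is fixed by $(\phi^*)^2$ too. This settles the degrees $k\leq n$. The others follow by duality, applying the same result to $\phi^t$.
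\end{proof}

\begin{prop}\label{key}
Let $Z$ be a connected smooth projective real variety of dimension $n-2$, let $\Gamma\in CH_{n-1}(Z\times X)$, and put $\theta=\Gamma\circ\Gamma^t$. Then $m(\theta)$ is even.
\end{prop}

\begin{proof}
We have $\theta^*=\Gamma_*\Gamma^*$, and $\Gamma^*$ lowers degrees by $2$. In particular $\theta^*$ kills $H^0(X)$ and $H^{2n}(X)$.

Suppose that $m(\theta)$ is odd. By Proposition \ref{link} we have $\theta^*h\neq0$, so $\Gamma^*h=1$ in $H^0_G(Z)=\Z/2$. A power of $\omega$ kills $h$, so $\omega$ is nilpotent on $Z$. Hence
\[Z(\R)=\emptyset.\]
Let $\rho$ be the rank of $1+\sigma$ on $H^n(X)$. We compute its parity in two ways.

\smallskip
\emph{First computation.} The Fitting decomposition for $\theta^*$ splits the exact sequence \eqref{les}. Let $A^*\subset H^*(X)$ and $A^*_G\subset H^*_G(X)$ be the summands on which $\theta^*$ is bijective. By Proposition \ref{link},
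\[A^*=\bigoplus_{0<k<2n}H^k(X).\]
The group $A^*_G$ is finite, because $\theta^*$ factors through $H^*_G(Z)$. It is therefore a direct sum of cyclic graded $(\Z/2)[\omega]$-modules of finite length, which we call strings. Each string starts in some degree and ends in some degree.

By \eqref{les}, the dimension of $A^k$ is the number of strings starting in degree $k$ plus the number ending in degree $k$. The rank $\rho$ of $\res\circ\tr$ is the number of strings that both start and end in degree $n$. We make three observations.
\begin{itemize}
\item No string ends in degree $<n$, by \eqref{lef}.
\item No string starts in degree $>n$. Otherwise its generator $u$ would restrict to the nonzero class of $H^{2n-2j}(X)$ for some $j$. The push-forward of $uh^j$ to $\operatorname{Spec}\R$ would then be $1$, although a power of $\omega$ kills $u$.
\item A string starting in degree $<n$ ends in degree $n$. Its generator is a polynomial in $\omega$ and $h$ killed by a power of $\omega$. Since $X(\R)\neq\emptyset$, this polynomial is a multiple of $h$, and Theorem \ref{vanish} applies.
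\end{itemize}
Thus every string starts or ends in degree $n$. It follows that $\dim H^n(X)=2\rho+s$, where $s=\sum_{k\neq n}\dim A^k$. We have $s=n-2$ for $n$ even. So for either parity of $n$,
\begin{equation}\label{first}
\chi(X(\C))=2+s+(-1)^n(2\rho+s)\equiv2+2\rho\pmod4.
\end{equation}

\smallskip
\emph{Second computation.} We use a classical property of free involutions: $\int_Zy\cdot\sigma y=0$ for all $y\in H^{n-2}(Z)$. Indeed, Steenrod's external square lifts $y\otimes y$ to the equivariant cohomology of $Z(\C)^2$ for the exchange of factors. Pulling it back by $(\mathrm{id},\sigma)$ shows that $y\cdot\sigma y$ comes from the manifold $Z(\C)/G$, so its integral vanishes.

Taking $y=\Gamma^*x$, and using that $m(\theta)$ is odd, we obtain $\langle x,\sigma x\rangle=0$ for all $x\in\overline P$. We also have $\langle x,x\rangle=0$ on $\overline P$. For $n$ odd this holds because the integral form is alternating. For $n$ even it holds because the middle Wu class of $X(\C)$ is a multiple of $\eta$, by \eqref{sw}. Hence the symmetric form
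\[\Phi(x,x')=\langle x,(1+\sigma)x'\rangle\]
on $H^n(X)$, which has rank $\rho$, is alternating on $\overline P$. If $n$ is odd, $\rho$ is therefore even.

Let $n$ be even. Theorem \ref{vanish} gives $\omega h^{n/2}=0$, so $\eta=(1+\sigma)z$ for some $z\in H^n(X)$. The isometric involution $\iota=(-1)^{n/2}\sigma^*$ of $H^n(X(\C),\Z)$ fixes $\eta$. Lift $z$ to an integral class and write $\eta=z+\iota z+2v$. Then $\iota v=v$, so $\langle v,\eta\rangle=2\langle v,z\rangle+2\langle v,v\rangle$ is even, and
\[d=\langle\eta,\eta\rangle\equiv2\langle z,\eta\rangle\pmod4.\]
Thus $\Phi(z,z)\equiv d/2$. The hyperplane $\overline P$ is the $\Phi$-orthogonal of $z$. So $\Phi|_{\overline P}$ has rank $\rho-1$ if $d/2$ is odd, and $\rho-2$ if $d/2$ is even. This rank is even, whence $\rho\equiv d/2\pmod 2$.

For either parity of $n$ we have found $2\rho\equiv(n+1)d\pmod4$. Together with \eqref{first}, this contradicts \eqref{chi}.
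\end{proof}

\begin{thm}\label{even}
Let $\phi\in CH_n(X\times X)$ be supported on $D\times X$ or on $X\times D$, for a closed subset $D\neq X$. Then $m(\phi)$ is even.
\end{thm}

\begin{proof}
We follow the proof of \cite[Theorem 1.4]{Vo17}. After transposing, we may assume that $\phi$ is supported on $D\times X$. By Hironaka's theorem there is a birational morphism $\tau\colon\widetilde X\to X$, with $\widetilde X$ smooth and projective, such that $\tau^{-1}(D)$ is a union of smooth real divisors $j_i\colon D_i\hookrightarrow\widetilde X$. Write
\[(\tau\times1)^*\phi=\sum_i(j_i\times1)_*\psi_i,\qquad\psi_i\in CH_n(D_i\times X).\]
For $x\in P$ we get $m(\phi)\,\tau^*x=\sum_ij_{i*}\psi_i^*x$.

The operator $\psi_{k*}j_k^*j_{i*}\psi_i^*$ comes from a real correspondence. By (S) there are integers $m_{ik}$ such that
\[\langle j_{i*}\psi_i^*x,\ j_{k*}\psi_k^*x'\rangle=m_{ik}\langle x,x'\rangle\qquad(x,x'\in P).\]
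Both pairings are $(-1)^n$-symmetric, so $m_{ik}=m_{ki}$. Hence
\[m(\phi)^2=\sum_{i,k}m_{ik}\equiv\sum_im_{ii}\pmod2.\]

Let $\mathcal N_i$ be the normal bundle of $D_i$. Then
\[m_{ii}\langle x,x'\rangle=\int_{D_i}c_1(\mathcal N_i)\cdot\psi_i^*x\cdot\psi_i^*x'.\]
By Bertini's theorem, $c_1(\mathcal N_i)$ is an integral combination of classes of connected smooth real divisors $Z\subset D_i$. So $m_{ii}$ is an integral combination of the numbers $m(\Gamma\circ\Gamma^t)$, where $\Gamma$ is the restriction of $\psi_i$ to $Z\times X$. These are even by Proposition \ref{key}.
\end{proof}

\section{Stable birational types over the field of real numbers}\label{s3}

\begin{thm}\label{main}
Let $X$ be as in Situation \ref{sit}, with $n\geq3$ and $X(\R)\neq\emptyset$, and assume {\rm(S)}. Then $X$ is not $CH_0$-trivial. Moreover, let $X'$ be a smooth projective real variety stably birational to $X$. Then:
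\begin{enumerate}
\item[(i)] $\dim X'\geq n$;
\item[(ii)] the Hodge structure $P\otimes\Q$ embeds in $H^n(X'(\C),\Q)$;
\item[(iii)] $H^i(X(\R),\Z/2)$ embeds in $H^i(X'(\R),\Z/2)$ for $i<n$.
\end{enumerate}
\end{thm}

\begin{proof}
We have $m(\Delta)=1$, so Theorem \ref{even} rules out a decomposition of the diagonal.

Let $n'=\dim X'$. Compose the graphs of a birational map $X\times\P^r\dashrightarrow X'\times\P^{r'}$ and of its inverse with fibre inclusions and projections. This gives correspondences
\[\alpha\in CH_n(X\times X'),\qquad\beta\in CH_{n'}(X'\times X),\]
which induce inverse isomorphisms on $CH_0$ over every extension of $\R$; see \cite[Example 16.1.11]{Fu}. Put $\phi=\beta\circ\alpha$. It fixes the class of the generic point in $CH_0(X_{\R(X)})$. By localization, $\phi-\Delta$ is supported on $D\times X$ for some $D\neq X$. Theorem \ref{even} shows that $m(\phi)$ is odd.

Since $\phi^*=\alpha^*\beta^*$, the map $\beta^*$ is injective on $P$, which proves (ii). If $n'<n$, the support of $\beta$ does not dominate $X$. Then $\phi$ is supported on some $X\times D$ with $D\neq X$, and $m(\phi)$ is even. This contradiction proves (i).

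Assertion (iii) is classical for $i=0$. Pick $x\in X(\R)$. By Proposition \ref{link}, we can add multiples of $x\times X$ and $X\times x$ to $\phi$ to obtain a correspondence $\phi_1$ that is bijective on all of $H^*(X)$. By \eqref{les}, the Fitting summand of $H^*_G(X)$ on which $\phi_1^*$ is nilpotent in each degree equals its own product with $\omega$. It is therefore zero. So $\phi_1^*$ is bijective on
\[H^k_G(X)\simeq H^k_G(X(\R),\Z/2)=\bigoplus_iH^i(X(\R),\Z/2)\,\omega^{k-i}\qquad(k>2n).\]

On the real locus, the equivariant class of $\phi_1$ is $\omega^n$ times its Borel--Haefliger class, plus terms of lower degree in $\omega$ \cite[Theorem 1.18]{BW20}. The equivariant Euler class of the normal bundle of $X(\R)$ in $X(\C)$ is $\omega^n$ plus terms of lower degree in $\omega$. By the localization formula, $\phi_1^*$ is therefore block triangular for the decomposition above. Its diagonal blocks give the action of the Borel--Haefliger class on the groups $H^i(X(\R),\Z/2)$, and they must be bijective. For $0<i<n$ the two correction terms act by zero, so the block factors through $H^i(X'(\R),\Z/2)$.
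\end{proof}

\subsection{Hypothesis (S)}
Fix $n\geq3$ and a family of kind (A) or (B), other than that of even-dimensional intersections of two quadrics. Let $U$ be the open subset of an affine space over $\Q$ that parametrizes the equations of its smooth members $X_u$. By Ehresmann's theorem, (L) holds on a union of components of $U(\R)$.

The next statement is standard; for rational parameters the argument is that of Terasoma \cite{Te}.

\begin{prop}\label{general}
Hypothesis {\rm(S)} holds for $X_u$ if the coordinates of $u\in U(\R)$ are algebraically independent over $\Q$. It also holds for a set of $u\in U(\Q)$ which is dense in $U(\R)$.
\end{prop}

\begin{proof}
The monodromy group of the family is Zariski dense in the symplectic or orthogonal group of $P\otimes\C$; see \cite[\S 4.4]{De} and \cite{Bea}, and \cite{CT} for double covers. In the orthogonal case the rank is at least $3$. Hence an endomorphism of $H^n(X_u(\C),\Q)$ that commutes with a subgroup of finite index is scalar on $P$.

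Let $\Pi$ be the image of the \'etale fundamental group of $U$ acting on $2$-adic cohomology. Suppose that the absolute Galois group of $\Q(u)$ maps onto $\Pi$. Every correspondence is cohomologous to one defined over a finite extension of $\Q(u)$. It thus commutes with an open subgroup of $\Pi$, and (S) follows.

This surjectivity holds when $u$ lies over the generic point of $U$. It also holds for all $u\in U(\Q)$ outside a thin set \cite[\S 10.6]{Se}, and the complement of a thin set is dense in $U(\R)$.
\end{proof}

\subsection{Spheres}

\begin{lemma}\label{transfer}
Let $R\subset R'$ be real closed fields, and let $X$ be a smooth projective geometrically connected $R$-variety. Then $X$ is $CH_0$-trivial if and only if $X_{R'}$ is, and $X(R)$ is semi-algebraically connected if and only if $X(R')$ is.
\end{lemma}

\begin{proof}
A decomposition of the diagonal over $R'$ spreads out over a smooth $R$-variety whose function field lies in $R'$. This variety has an $R$-point by the Artin--Lang theorem, and we specialize there. For the second assertion, see \cite[Proposition 5.3.6]{BCR}.
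\end{proof}

\begin{thm}\label{spheres}
In the family above, the members $X$ such that $X(\R)$ is diffeomorphic to $S^n$ lie in uncountably many stable birational classes over $\R$. Some of them are defined over $\Q$ and have the following property: for every real closed field $R$, the space $X(R)$ is semi-algebraically connected and $X_R$ is not $CH_0$-trivial.
\end{thm}

\begin{proof}
In case (A), order the degrees $d_1,\dots,d_c$ so that $d_1$ is even. The equations
\begin{equation}\label{sphere}
(x_1^2+\dots+x_N^2)^{d_1/2}=x_0^{d_1},\qquad x_0^{d_i-1}x_i=0\quad(2\leq i\leq c)
\end{equation}
cut out a sphere $S^n$ transversally in $\P^N(\R)$. In case (B), with $\deg f=2e$, use $y^2=x_0^{2e}-(x_1^2+\dots+x_n^2)^e$. Small smooth perturbations form a nonempty open set $\Omega\subset U(\R)$ over which the real locus is a sphere. In particular (L) holds there. The second assertion now follows from Proposition \ref{general}, Theorem \ref{main} and Lemma \ref{transfer}.

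Fix a smooth projective real variety $X'$, and a small ball in $U(\C)$ centred in $\Omega$. Each of the countably many linear injections $P\otimes\Q\to H^n(X'(\C),\Q)$ is a morphism of Hodge structures for at most one value of the period map. The period map is not constant, since the monodromy is infinite. So its fibres meet $\Omega$ in sets of measure zero. By Theorem \ref{main}(ii), the $u\in\Omega$ for which $X_u$ is stably birational to $X'$ form a set of measure zero. This proves the first assertion.
\end{proof}

\begin{rmk}
Let $r\geq2$, and let $n_1,\dots,n_r\geq1$ have sum $n\geq3$, with $n$ odd if $r=2$. The $r$ quadratic equations
\[x_{i,0}^2+\dots+x_{i,n_i}^2=x_0^2\qquad(1\leq i\leq r)\]
define a singular rational variety with real locus $S^{n_1}\times\dots\times S^{n_r}$. A very general small perturbation has the same real locus and is not stably rational. By Theorem \ref{main}(i) and (iii), two such perturbations can be stably birational only if their $n_i$ agree up to order.
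\end{rmk}

\begin{rmk}
Condition (L) holds when $X$ lies on a quadric of Witt index $1$, but it is weaker than this, even for intersections of quadrics. The equations
\[x^2-y^2=z_1x_0,\qquad2xy=z_2x_0,\qquad z_1^2+\dots+z_{n+1}^2=x_0^2+x^2+y^2\]
cut out a sphere transversally in $\P^{n+3}(\R)$. Every nonzero form in this net has at least two positive and two negative eigenvalues. Both properties persist under perturbation.
\end{rmk}

\subsection{Recovering a variety from its stable birational class}

\begin{thm}\label{torelli}
Let $X$ be a very general real complete intersection of odd dimension $n\geq3$ and degree divisible by $4$, with a real point, satisfying {\rm(L)}. Let $X'$ be a smooth real complete intersection of the same dimension and multidegree, stably birational to $X$.
\begin{enumerate}
\item[(a)] If $X$ is a hypersurface, then $X'\simeq X$ over $\R$.
\item[(b)] If $X$ is an intersection of two quadrics and $n\geq7$, then $X'_\C\simeq X_\C$.
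\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{main}(ii), the rational Hodge structures of $X$ and $X'$ in degree $n$ are isomorphic.

(a) By Donagi's generic Torelli theorem, in the form recalled in the introduction of \cite{Vo22}, this Hodge structure determines a very general hypersurface among the smooth ones of the same degree and dimension. None of the exceptions to that theorem has $4\mid d$ and $n$ odd. So $X'_\C\simeq X_\C$. As $X_\C$ has no nontrivial automorphism, the isomorphism is unique, hence real.

(b) Write $n=2g-1$. By \cite{Re}, the intermediate Jacobian of $X_\C$ is the Jacobian of a hyperelliptic curve of genus $g$, and this curve determines $X_\C$. For $g\geq4$, the Jacobian of a very general hyperelliptic curve is isogenous to the Jacobian of no other curve \cite{NP,GFS}.
\end{proof}

\section{Examples over non-archimedean real closed fields}\label{s4}

In this section $R$ is a non-archimedean real closed field, for instance $\puiseux$. Multidegrees have all their entries at least $2$.

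\subsection{Specialization}
We use a variant of \cite[Th\'eor\`eme 3.1]{CPS} in which the special fibre may be reducible.

\begin{prop}\label{special}
Let $Y\subset\P^N_\Q$ be a complete intersection of dimension $n\geq1$, with smooth locus $V$. Suppose that:
\begin{enumerate}
\item[(a)] $Y(\R)$ is connected and contained in $V$;
\item[(b)] for some field $F\supset\R$, two points of $V(F)$ have distinct classes in $CH_0(V_F)$.
\end{enumerate}
Then there is a smooth complete intersection $X$ over $R$, of the same dimension and multidegree, such that $X(R)$ is semi-algebraically connected and $X$ is not $CH_0$-trivial.
\end{prop}

\begin{proof}
Let $f_i$ be the equations of $Y$, and let $f_i'$ be those of a smooth complete intersection over $\Q$ of the same multidegree. The equations $f_i+tf_i'$ define a family which is flat near $t=0$ and has smooth generic fibre $X$ over $\Q(t)$. For such a family, when the real points of the special fibre are smooth, $X(\puiseux)$ has as many semi-algebraic components as $Y(\R)$ \cite[Th\'eor\`eme 1.1]{CPS}. It is therefore semi-algebraically connected.

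The two points of (b) lift to $F[\![t]\!]$-points by Hensel's lemma. For each $m\geq 1$, the specialization and restriction maps \cite[\S 20.3]{Fu}
\[CH_0(X_{F(\!(t^{1/m})\!)})\to CH_0(Y_F)\to CH_0(V_F)\]
separate the lifts. Their classes thus remain distinct over $\bigcup_mF(\!(t^{1/m})\!)$, a field containing $\puiseux$. So $X_{\puiseux}$ is not $CH_0$-trivial.

Finally, the real closure of $\Q(t)$ in $\puiseux$ embeds in $R$, with $t$ sent to a positive infinitesimal. We conclude by Lemma \ref{transfer}.
\end{proof}

\subsection{Arbitrary multidegrees}

\begin{thm}\label{alltypes}
Let $n\geq3$, and let $(d_1,\dots,d_c)$ be a multidegree other than $(2)$, $(3)$ and $(2,2)$. There is a smooth complete intersection $X$ over $R$, of this multidegree and of dimension $n$, such that $X(R)$ is semi-algebraically connected and $X$ is not $CH_0$-trivial.
\end{thm}

\begin{proof}
By Theorem \ref{spheres}, we may assume that $4\nmid d_1\cdots d_c$. Put $e_i=2$ for all $i$ if $c\geq2$, and $e_1=4$ if $c=1$. Then $d_i\geq e_i$, the product of the $e_i$ is divisible by $4$, and the set $I=\{i:d_i>e_i\}$ is nonempty.

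Put $g_i=1$ for $i\notin I$. Choose rational forms $p_i$ of degree $e_i$, and $g_i$ of degree $d_i-e_i$ for $i\in I$, such that:
\begin{itemize}
\item $p_i$ is positive definite for $i\in I$;
\item the $g_i$ with $i\in I$ and the $p_i$ with $i\notin I$ cut out a connected submanifold of $\P^{n+c}(\R)$ transversally;
\item every subset of the nonconstant forms $p_i$, $g_i$ defines a smooth complete intersection.
\end{itemize}
The first two conditions are open, and the third holds on a Zariski dense open set. To meet the second, use \eqref{sphere} if one of the degrees involved is even. Otherwise use the coordinates $x_1,\dots,x_c$, multiplied by powers of $\sum_jx_j^2$.

Let $Y$ be defined by the forms $p_ig_i$. It satisfies condition (a) of Proposition \ref{special}. Over $\R$, put
\[D=\{p_1=\dots=p_c=0\},\qquad B_i=D\cap\{g_i=0\}\quad(i\in I),\qquad F=\R(D).\]
Each $B_i$ is a smooth complete intersection of dimension $n-1$, of degree divisible by $4$, with no real point. Theorem \ref{vanish} gives $\omega^n=0$ on $B_i$. On the other hand, $\omega^n\neq0$ on $D$ by \eqref{lef}.

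It follows that every closed point of $(B_i)_F$ has even degree. Indeed, the closure in $D\times B_i$ of a point of odd degree would induce an $\omega$-linear map $H^*_G(B_i)\to H^*_G(D)$ sending $1$ to $1$.

So the degree modulo $2$ is well defined on $CH_0(D^\circ_F)$, where $D^\circ=D\setminus\bigcup_iB_i$. As $D^\circ$ is open in the smooth locus $V$ of $Y_\R$, we obtain a homomorphism
\[CH_0(V_F)\to CH_0(D^\circ_F)\to\Z/2.\]
It sends the generic point of $D$ to $1$ and any real point of $Y$ to $0$. This is condition (b).
\end{proof}

\subsection{Smooth intersections of two quadrics}

\begin{thm}\label{twoquadrics}
Let $n\geq3$. If $n$ is not a power of $2$, there is a smooth intersection of two quadrics $X\subset\P^{n+2}_R$ such that $X(R)$ is semi-algebraically connected and $X$ is not $CH_0$-trivial. If $n$ is a power of $2$, every smooth intersection of two quadrics $X\subset\P^{n+2}_R$ with $X(R)$ semi-algebraically connected is stably rational.
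\end{thm}

\begin{proof}
Suppose first that $n=l+k$ with $l=2^j$ and $1\leq k<l$. Recall that the symbol $\omega^j$ vanishes over any field in which the sum of $l$ squares is isotropic. Define $Y\subset\P^{n+2}$ by
\[a_1^2+\dots+a_l^2=w^2-z^2,\qquad b_0^2+\dots+b_k^2=4w^2-z^2.\]
Its singular locus is the union of the quadrics
\[\{w=z=b=0,\ \textstyle\sum a_i^2=0\}\quad\text{and}\quad\{w=z=a=0,\ \sum b_i^2=0\}.\]
Hence $Y$ is geometrically integral, and $\omega^j$ vanishes in the residue field of every singular point. Moreover $Y(\R)\simeq S^l\times S^k$. So condition (a) of Proposition \ref{special} holds. Consider the class
\[\alpha=\omega^j\cup(g)\in H^{j+1}(\R(Y),\Z/2),\qquad g=\frac{w-z}{2w-z}.\]

We show that $\alpha$ is unramified. Set $w=1$, and let $v$ be a discrete valuation of $\R(Y)$, trivial on $\R$. The residue of $\alpha$ is $v(g)\,\omega^j$, so we may assume that $\omega^j\neq0$ in the residue field. Then nonzero sums of $l$ squares have even valuation. As $k+1\leq l$, this applies to $(1-z)(1+z)$ and to $(2-z)(2+z)$. At least three of these four factors have valuation $\min(0,v(z))$. Hence all four valuations have the same parity, and $v(g)$ is even.

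Next, $\alpha\neq0$. Let $K$ be the function field of the sphere $z^2+\sum b_i^2=4$. Then $\R(Y)$ is the function field of the $K$-quadric $\sum a_i^2=1-z^2$. By \cite[Theorem 2.1]{OVV}, the kernel of $H^{j+1}(K,\Z/2)\to H^{j+1}(\R(Y),\Z/2)$ is generated by $\omega^j\cup(1-z^2)$. At an ordering of $K$ with $1<z<2$ we have $g<0$, so $\omega^j\cup(g)\neq0$ over $K$. At an ordering with $-2<z<-1$ we have $g>0>1-z^2$, so $\omega^j\cup(g)$ differs from the generator.

Let $F=\R(Y)$, and let $\widetilde Y\to Y_\R$ be a resolution which is an isomorphism over the smooth locus $V$. Evaluation of $\alpha$ at closed points, followed by corestriction, defines a homomorphism $CH_0(\widetilde Y_F)\to H^{j+1}(F,\Z/2)$; see \cite[Corollary 2.9]{Me}. If a closed point lies over the singular locus, then $\alpha$ vanishes after extending scalars to its residue field, so its value there is zero. The homomorphism thus factors through $CH_0(V_F)$. It sends the generic point to $\alpha\neq0$, and a real point with $g>0$ to $0$. This gives condition (b) and proves the first assertion.

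Now let $n=2^j$. We argue as is done for $n=4$ in \cite[\S 6]{CPS}. Having an $R$-point, $X$ is birational to a smooth projective quadric bundle over $\P^1_R$ \cite[Th\'eor\`eme 6.4]{CPS}. Its generic fibre is defined by a form $q$ of rank $2^j+1$ over $R(u)$, which we scale so that it represents $1$. By connectedness, the image of the real points is either $\P^1(R)$ or an interval, which we may take to be $u\geq0$. Put $g=1$ in the first case and $g=u$ in the second.

At almost every point of $\P^1(R)$, the form $q$ is indefinite if $g>0$ and positive definite if $g<0$. In both cases it embeds there in the Pfister form $2^j\langle1,-g\rangle$, which has larger rank. By Witt's local--global principle for subforms \cite[Th\'eor\`eme 6.2]{CPS}, it embeds in this form over $R(u)$. Thus $q$ is a Pfister neighbour, and its quadric is stably birational over $R(u)$ to $a_1^2+\dots+a_n^2=g$. The total space of the latter is $R$-rational.
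\end{proof}

Quadrics with a rational point are rational. Theorems \ref{alltypes} and \ref{twoquadrics} therefore decide, for every family of complete intersections of dimension at least $3$ other than cubic hypersurfaces, whether semi-algebraic connectedness implies stable rationality over $R$.

\end{document}
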